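\documentclass[11pt]{amsproc}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\host}{host}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Interactive Computation over Any Noisy Network:\\ Coding with Sublogarithmic Overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how much a distributed protocol must slow down when the links of the network are noisy. There are $n$ parties at the vertices of an undirected graph. In each round every party sends one bit to each neighbor, and every bit is flipped independently with a constant probability. The parties must recover the execution that would have taken place without noise.

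In 1994, Rajagopalan and Schulman showed that a multiplicative overhead of $O(\log n)$ rounds is enough on every graph. Smaller overheads were later found for particular topologies, and Braverman, Efremenko, Gelles and Haeupler proved that the star needs $\Omega(\log n/\log\log n)$. It has remained open whether some topology needs the full logarithmic factor.

We show that none does. On every $n$-vertex graph, any protocol of $R$ rounds can be simulated with high probability in
\[
O\Big(R\cdot\frac{\log n}{\log^*\log^* n}+\log n\Big)
\]
noisy rounds. The worst-case overhead of multiparty interactive coding is therefore $o(\log n)$.
\end{abstract}

\section{Introduction}

Distributed protocols are usually designed for links that never err. Running them over noisy links is not just a matter of applying an error-correcting code, since each message may be a single bit that depends on the bit received a moment earlier. For two parties, Schulman~\cite{Sch96} showed that interaction can nevertheless be protected at the cost of a constant factor. A central question for larger networks is how this cost grows with the number of parties.

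We work in the model of Rajagopalan and Schulman~\cite{RS94}. Communication proceeds in synchronous rounds on an $n$-vertex undirected graph. Every edge carries one bit in each direction per round, and each bit is flipped independently with a fixed probability $\eps<1/2$. The \emph{overhead} of a coding scheme is the factor by which it increases the number of rounds of a long protocol. Rajagopalan and Schulman achieved overhead $O(\log(\Delta+1))$ on graphs of maximum degree $\Delta$, which is $O(\log n)$ in the worst case. The logarithm is the time needed for a party to hear all of its neighbors correctly over the direct links.

Two ways around this bound are known. Alon, Braverman, Efremenko, Gelles and Haeupler~\cite{ABEGH} obtained constant overhead on cliques, and on regular graphs of degree $n^{\Omega(1)}$ with constant mixing time, by relaying through other parties. Braverman, Efremenko, Gelles and Haeupler~\cite{BEGH} obtained overhead $O(\log n/\log\log n)$ on the star by having the leaves send their possible answers in advance, and they proved a matching lower bound. Each method relies on its particular topology. For general graphs the bound stayed at $O(\log n)$, and it was not known whether some graph requires it.

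\subsection{Our results}

We give a coding scheme with overhead $o(\log n)$ on \emph{all} graphs. Precisely, the overhead is $O(\log n/\log^*\log^* n)$, and the error probability decays exponentially with the length of the protocol. Hence no family of networks requires logarithmic overhead, and the bound of~\cite{RS94} is not tight as a function of $n$.

The saving grows very slowly, and we do not determine the exact worst case, which now lies between $\Omega(\log n/\log\log n)$ and our bound. The result is information-theoretic. The scheme is designed for the given graph, and we do not bound local computation.

\subsection{Our Techniques}

On a star, even one round takes $\Omega(\log n)$ noisy rounds to simulate. Our main step shows that this much time always suffices for a growing number of rounds.

\begin{theorem}\label{thm:block}
For every $\eps<1/2$ there are constants $c_0,C_0>0$ such that the following holds for all large $n$ and all $1\le k\le c_0\log^*\log^* n$. On every $n$-vertex graph, every $k$-round protocol can be simulated in $C_0\log n$ noisy rounds. The simulation is correct outside an event of probability at most $n^{-2}$ that depends only on the noise, and not on the protocol or the inputs.
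\end{theorem}

A set of vertices with few leaving edges can run the protocol on every possible sequence of incoming bits, and hand over a table of its answers. This extends the treatment of leaves in~\cite{BEGH}. A vertex that lies in no such set has many edge-disjoint paths to a set of roots, and would like to protect its messages by sending copies along them. The difficulty is that these paths may be heavily congested. Since a wrongly decoded bit looks like any other, we cannot reserve the paths for the few messages that turn out to need them.

We solve this by letting the messages protect one another. Suppose that the pairs of parties who wish to communicate form a graph that is not very sparse. We cover this graph many times by cycles of length $o(\log n)$, any two of which share at most one edge, and we send each bit the long way around its cycles. The pairs left over have small out-degree, so each can move one step toward the roots at little cost in congestion. We then repeat. To make this fast, we need a code on a cycle under which noise on an edge harms only the bits that cross that edge.

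Tables and messages together form a shallow circuit laid out on the network. We evaluate all of its layers at the same time, with each wire carrying a slowly changing measure of confidence. A standard rewinding argument then extends the result to protocols of any length.

\begin{theorem}\label{thm:main}
Fix $\eps<1/2$, and let $n$ be large. Every $R$-round protocol on every $n$-vertex undirected graph can be simulated in
\[
O\Big(R\cdot\frac{\log n}{\log^*\log^* n}+\log n\Big)
\]
noisy rounds, with error probability at most $n^{-1-\Omega(R/\log^*\log^* n)}$.
\end{theorem}

\subsection{Related Work}

The closest results are those of~\cite{RS94,ABEGH,BEGH} described above. Gelles~\cite{Gel17} surveys the area. Gelles and Kalai~\cite{GK} proved an $\Omega(\log n)$ lower bound on the cycle in a different model, where parties may stay silent and the cost is the number of bits sent. It does not apply to rounds. Hoza and Schulman~\cite{HS} study arbitrary topologies under adversarial noise.

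Relaying a message over many noisy hops is studied in information theory under the name \emph{information velocity}. Ling and Scarlett gave multi-scale codes for long chains~\cite{LS1}, and related the error exponent of a network to maximum flows~\cite{LS2}. The idea that a relay should forward its confidence along with its guess comes from this line of work. Our rule for combining confidences is the min-sum rule of iterative decoding.

In the gossip model, Censor-Hillel, Haeupler, Kelner and Maymounkov~\cite{CHKM} let neighbors exchange messages indirectly and iterate on the pairs that remain. They also handle hereditarily sparse graphs by assigning few edges to each vertex. We use both ideas. Low-congestion cycle covers were used against adversarial edges by Parter and Yogev~\cite{PY} and by Hitron and Parter~\cite{HP}. We cannot afford the logarithmic factors in such covers, and we avoid them by leaving a sparse graph uncovered. Our cycles are found by counting closed walks, following the approach to rainbow cycles of Janzer~\cite{Jan} and of Kim, Lee, Liu and Tran~\cite{KLLT}.

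\section{Preliminaries and Definitions}

\subsection{The Model}

Let $G$ be a simple undirected graph on $n$ vertices. In a \emph{protocol}, each bit that a party sends is a function of its input and of the bits it received in earlier rounds. Random coins are treated as part of the input. The \emph{transcript} of a party is the list of bits it receives. A simulation is correct if every party outputs its noiseless transcript. A \emph{noise event} is an event determined by which transmissions are flipped.

The \emph{congestion} of a family of walks is the largest number of times that an edge is traversed. Logarithms are binary, and $\log^{(j)}$ and $\exp^{(j)}$ are the $j$-fold iterates of $\log x$ and $2^x$. Constants may depend on $\eps$, and $n$ is assumed to be large.

\subsection{Tree Codes and Shadows}

We use Schulman's theorem on tree codes~\cite{Sch96} in the following form. Strings over any finite alphabet can be encoded online, one symbol for one symbol, into another finite alphabet, so that if two strings of length $t$ first differ at position $i$, their encodings differ in at least half of the positions in $[i,t]$.

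\begin{definition}
Let $X$ be a set of pairs $(e,t)$, where $e$ is a directed edge and $t$ is a time. A set $\{e\}\times J$, with $J$ an interval of times, is \emph{dense} if at least a quarter of it lies in $X$. The \emph{shadow} $X^*$ is the union of all dense sets. A random set $X$ is \emph{$q$-sparse} if $\Pr[Y\subseteq X]\le q^{|Y|}$ for every fixed $Y$.
\end{definition}

Suppose that a tree code is sent over $e$, that $X$ contains all corrupted transmissions, and that the receiver decodes to a nearest codeword at time $t$. If the first wrong position is $i$, then at least a quarter of the symbols in $[i,t]$ were corrupted. Thus
\begin{equation}\label{eq:tree}
\{e\}\times[i,t]\subseteq X^*.
\end{equation}

\begin{lemma}[Shadow Lemma]\label{lem:shadow}
There is a constant $q_0>0$ such that if $X$ is $q$-sparse and $q\le q_0$, then $X^*$ is $q^{1/10}$-sparse.
\end{lemma}

The next lemma is essentially the combinatorial part of~\cite{RS94}. Both lemmas are proved in Appendix~\ref{app:tree}.

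\begin{lemma}[Rewinding Lemma]\label{lem:rewind}
There is a finite alphabet $\Sigma_0$ such that every $R$-round protocol on any graph has, for every $T\ge 2R$, a $T$-round simulation over $\Sigma_0$ with the following property. Suppose that $X$ contains all corrupted transmissions and the simulation is incorrect. Then there are vertices $v_1,\dots,v_T$, with consecutive ones equal or adjacent, such that for at least $T/4$ values of $t$, some edge $e$ entering $v_t$ has $(e,t)\in X^*$.
\end{lemma}

We call such a sequence of vertices, together with the pairs $(e,t)$, a \emph{witness}.

\section{Relaying Many Bits Along a Walk}\label{sec:relay}

We will need every vertex of a long cycle to send a bit almost all the way around, in time proportional to the length of the cycle. Each bit must survive arbitrary noise on the part of the cycle that it does not cross. The Rewinding Lemma alone does not give this, since one bad edge can stall the whole simulation.

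\begin{definition}
A \emph{track} is a walk in $G$ together with a family of nonempty subwalks, called \emph{intervals}. No interval repeats an edge of $G$. Each position of the walk is the start of at most one interval and the end of at most one interval.
\end{definition}

\begin{theorem}\label{thm:relay}
There are constants $C_1,\gamma>0$ with the following property. Given tracks of length at most $g$ and congestion at most $c$, and given $T\ge C_1cg$, one bit can be sent from the start to the end of every interval in $T$ noisy rounds. The bit of an interval $I$ arrives correctly outside an event of probability at most $2^{-\gamma T}$ that is determined by the noise on the edges of $I$.
\end{theorem}

\begin{proof}
Each track will run a protocol over a fixed alphabet $\Sigma_1$. Let $q_1$ be a sufficiently small absolute constant, and let $q=q_1^c$. We group the rounds into \emph{steps} of $\beta c$ rounds. In one step a directed edge carries at most $c$ symbols of $\Sigma_1$. We encode them together by a binary code of constant rate and relative distance, and repeat each bit a constant number of times. For a large constant $\beta$, decoding succeeds outside a noise event of probability at most $q$. Let $X$ be the set of pairs (edge, step) for which this event occurs. These events are independent.

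Let $\tau$ be the largest power of two that is at most $T/(\beta c)$. We may assume that $g$ is a power of two and that $\tau/g$ exceeds any desired constant.

Fix a track. For $0\le a\le\log g$, cut it into aligned \emph{arcs of level $a$}, each with $g/2^a$ edges. Partition each interval into the maximal arcs that it contains. This uses at most two arcs of each level. An interval that uses an arc of level $a\ge1$ has an endpoint in the parent arc. So each arc of level $a$ is used by at most $6g/2^a$ intervals. For level $a$, divide the $\tau$ steps into \emph{slots} of length $\sigma_a$ and \emph{epochs} of length $E_a$, where
\[
\sigma_a=2^{1+\lfloor a/2\rfloor},\qquad E_a=\tau/2^{8+\lfloor a/4\rfloor}.
\]

\begin{quote}
\small\sl
\texttt{Relay:}
\begin{itemize}
\item[1.] {\it (Slots)} Each directed edge of the track runs one tree code for all $\tau$ steps. For each level $a$ and each slot, the sender inserts one symbol of $\Sigma_0$ at step $\sigma_a/2$ of the slot. The receiver decodes that symbol at the end of the slot.
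\item[2.] {\it (Epochs)} In each of its epochs, an arc of level $a$ moves $a+9$ bits from its first vertex to its last, for every interval that uses it. It does so by a fresh application of the Rewinding Lemma, with slots as rounds.
\item[3.] {\it (Signals)} For an interval with arcs $J_1,\dots,J_m$, define functions $\varphi_0,\dots,\varphi_m$ from steps to $[0,1]$. The function $\varphi_0$ is constantly equal to the bit being sent. In epoch $j\ge2$, the arc $J_i$, of level $a$, moves the average of $\varphi_{i-1}$ over epoch $j-1$, rounded to a multiple of $E_a/\tau$. The value received, clipped to $[0,1]$, is the value of $\varphi_i$ throughout epoch $j+1$. In the first two epochs $\varphi_i=0$.
\item[4.] The end of the interval outputs the bit nearest to the average of $\varphi_m$.
\end{itemize}
\end{quote}

Level $a$ inserts symbols only at steps of $2$-adic valuation $\lfloor a/2\rfloor$. So at most two symbols are inserted per step, and a fixed alphabet $\Sigma_1$ suffices. Without noise, the task in item 2 takes at most $(6a+55)g/2^a$ rounds by pipelining. An epoch has $s_a=E_a/\sigma_a\ge\tau/2^{9+3a/4}$ slots, which is at least twice that number when $\tau/g$ is large. So the protocol is well defined.

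Now fix an interval $I$ and one of its arcs, of level $a$. Call a slot on a directed edge \emph{damaged} if its second half lies in $X^*$. By~\eqref{eq:tree}, only damaged slots deliver wrong symbols. By the Shadow Lemma, the set of damaged slots is $q^{\sigma_a/20}$-sparse. Its own shadow, with time measured in slots, is therefore $q^{\sigma_a/200}$-sparse.

Call an epoch \emph{bad} if this shadow contains a witness for it. Every other epoch delivers its data correctly. There are at most $18^{s_a}$ possible witnesses for an epoch: at most $2^{s_a}$ starting vertices, $3^{s_a}$ sequences of moves, and $3^{s_a}$ choices of entering edges. Hence any $j$ given epochs of the arc are all bad with probability at most
\[
\big(18^{s_a}q^{E_a/800}\big)^j\le q^{jE_a/1000}.
\]
Different arcs of $I$ use different edges of $G$, so they are independent. Together they have at most $\sum_a2\tau/\sigma_a\le4\tau$ epochs. The bad epochs therefore have total length at least $\tau/4$ with probability at most $2^{4\tau}q^{\tau/4000}\le2^{-\gamma T}$. This is the event in the statement.

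Suppose that it does not occur. The sums of $\varphi_i$ and of $\varphi_{i-1}$ over all steps differ by at most $2E_a$ because of the delay, plus $E_a$ because of rounding, plus the total length of the bad epochs of $J_i$. So the sums of $\varphi_m$ and $\varphi_0$ differ by at most
\[
6\sum_aE_a+\frac{\tau}{4}\le\frac{3\tau}{16}+\frac{\tau}{4}<\frac{\tau}{2},
\]
and the output is correct.
\end{proof}

\section{Protecting All but a Sparse Set of Links in $o(\log n)$ Rounds}\label{sec:cycles}

A bit that is sent along $K$ edge-disjoint intervals is lost with probability $2^{-\Omega(KT)}$. So $T$ can be about $(\log n)/K$. We first find such detours for all but a sparse set of edges, and then combine them with Theorem~\ref{thm:relay}.

\subsection{Packing Nearly Disjoint Cycles}

Multigraphs have no loops, and two parallel edges form a cycle. We use the standard fact that if every subgraph has average degree at most $b$, then the edges can be oriented with out-degree at most $b$. The following lemma is proved in Appendix~\ref{app:cycle}.

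\begin{lemma}\label{lem:cycle}
Let $t\ge b\ge100$ be integers with $t$ even. Let $H$ be a multigraph with a family of edge sets, called \emph{blocks}. Suppose that each block has at most $t$ edges, at most two of them at any vertex, and that each edge is in at most $b$ blocks. Suppose also that every subgraph with at most $t^{600}$ edges has average degree at most $b$.

If some subgraph with at most $b^t$ edges has average degree at least $b^{13}$, then $H$ has a cycle of length at most $t$ that meets each block in at most one edge.
\end{lemma}

When no such cycle exists, the lemma passes from the sparsity of small subgraphs to the sparsity of exponentially larger ones. After $O(\log^*n)$ applications we reach the whole graph.

\begin{theorem}\label{thm:packing}
Let $K$ be an integer with $\log^*n\le K\le\log^{(5)}n$. Every multigraph with at most $n^3$ edges has a family of cycles of length at most $(\log n)/K^3$ such that
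\begin{itemize}
\item[(i)] any two cycles share at most one edge, and each edge is on at most $K$ cycles;
\item[(ii)] the edges on fewer than $K$ cycles can be oriented with out-degree at most $\exp^{(2)}(O(K))$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $g$ be the largest even integer that is at most $(\log n)/K^3$. Call a cycle of length at most $g$ \emph{admissible} if adding it to the family preserves (i). Starting from the empty family, add a shortest admissible cycle for as long as one exists. Define
\[
t_0=2^{4K^3},\qquad t_{j+1}=\min\big\{g,\;2\lfloor2^{t_j/2000}\rfloor\big\},\qquad b_j=t_0^{\,3\cdot13^j}.
\]
The first index $m$ with $t_m=g$ satisfies $1\le m=O(\log^*n)$. Hence $b_m\le\exp^{(2)}(O(K))\le g$. For $j<m$ we have $t_{j+1}^{600}\le2^{t_j/2}$, and induction gives $t_{j+1}\ge b_j$.

Consider the first moment at which no admissible cycle has length at most $t_j$. All cycles chosen so far have length at most $t_j$. Let $H_j$ consist of the edges that are on fewer than $K$ of them, so that $H_{j+1}\subseteq H_j$. We claim that every subgraph of $H_j$ with at most $2^{t_j/2}$ edges has average degree at most $b_j$.

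For $j=0$, color the edges greedily with $Kt_0$ colors so that edges on a common chosen cycle get different colors. A monochromatic cycle in $H_0$ of length at most $t_0$ would be admissible, so there is none. A graph of average degree at least $4$ contains a subgraph of minimum degree at least $3$, and if its girth exceeds $t_0$, it has more than $2^{t_0/2}$ edges. So each color contributes less than $4$ to the average degree, and the total is at most $4Kt_0\le b_0$.

For the inductive step, apply Lemma~\ref{lem:cycle} to $H_{j+1}$ with $t=t_{j+1}$ and $b=b_j$. The blocks are the cycles chosen so far, restricted to $H_{j+1}$. A cycle as in the lemma would be admissible. So every subgraph of $H_{j+1}$ with at most $b_j^{t_{j+1}}$ edges has average degree below $b_{j+1}$, which proves the claim.

In the last step $b_{m-1}^{\,g}\ge n^3$. So every subgraph of $H_m$ has average degree at most $b_m$, and (ii) follows.
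\end{proof}

\subsection{Sending Bits the Long Way Around}

\begin{corollary}\label{cor:serve}
Let $c$ be an integer with $\log^*n\le c\le\log^{(6)}n$. Any family of nonempty paths in $G$, of length and congestion at most $c$, can be split into \emph{served} and \emph{residual} paths so that the following hold.
\begin{itemize}
\item[(i)] Each residual path is assigned to one of its two ends, and each vertex is assigned at most $\exp^{(3)}(c)$ paths.
\item[(ii)] In at most $(\log n)/c$ noisy rounds, one bit can be sent from the first to the last vertex of every served path. All bits arrive correctly outside a noise event of probability at most $n^{-3}$.
\end{itemize}
\end{corollary}

\begin{proof}
There are at most $cn^2\le n^3$ paths. Split them greedily into $c^2$ classes of pairwise edge-disjoint paths. We treat the classes one after another, for $T=\lfloor(\log n)/c^3\rfloor$ rounds each.

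View a class as a multigraph in which each path is an edge between its ends. Apply Theorem~\ref{thm:packing} with $K=c^4$, and call a path served if it is on $K$ cycles. Part (i) follows from the orientation.

Each cycle is a closed walk in $G$ without repeated edges. Make two tracks from it by going around twice in each direction. For a served path from $u$ to $v$ on this cycle, the rest of the closed walk leads from $u$ to $v$. We make it an interval of the appropriate track, starting in the first lap. The tracks have congestion at most $4K$ and length at most $2c(\log n)/K^3$, so Theorem~\ref{thm:relay} applies.

Two cycles through a served path have no other path in common. So the $K$ intervals of this path are edge-disjoint in $G$, and their error events are independent. The receiver takes a majority vote, which is correct unless at least $K/2$ of these events occur. That has probability at most $2^K2^{-\gamma TK/2}=n^{-\Omega(c)}\le n^{-6}$. A union bound gives (ii).
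\end{proof}

\section{Simulating Protocols on General Graphs}\label{sec:sim}

In this section we prove Theorems~\ref{thm:block} and~\ref{thm:main}. Let $k\le c_0\log^*\log^*n$. Call a quantity \emph{bounded} if it is at most $\exp^{(O(k))}(1)$, and \emph{tame} if it is at most $\exp^{(j)}(\log^*n)$ for a bounded $j$. Only finitely many constants are hidden in these uses of $O(k)$, and none depends on $c_0$. We can therefore choose $c_0$ so small that every bounded quantity below is at most $\log\log^*n$. Every tame quantity is then at most $\log^{(6)}n$.

\subsection{Moving Residual Links Toward the Roots}

A \emph{$K$-fan} at a vertex is a list of $K$ edge-disjoint paths that start there. Paths of length zero are allowed. The last vertices of the paths are the \emph{tips}. A \emph{request} consists of a walk from a vertex $x$ to a vertex $v$, a $K$-fan at $x$, and a $K$-fan at $v$. The number $K$ may vary between requests. Note that the next lemma assumes nothing about the congestion of the fans.

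\begin{lemma}\label{lem:fans}
Consider requests in which the numbers $K$, the lengths of all walks and fan paths, and the congestion of the walks are bounded. We can declare some requests \emph{exceptional}, and charge each of these to one of its tips, so that each vertex is charged a tame number of times. For every other request and every $l\le K$, we can choose prefixes of the $l$-th paths of its two fans, ending at vertices $x_l$ and $v_l$, so that
\begin{itemize}
\item[(i)] the prefixes have tame congestion;
\item[(ii)] for some bounded $j$, one bit can be sent from $x_l$ to $v_l$ for all these pairs in $j\log n/\log^*n$ noisy rounds, correctly outside a noise event of probability at most $jn^{-3}$.
\end{itemize}
\end{lemma}

\begin{proof}
Initially all prefixes are empty and all pairs $(x_l,v_l)$ are active. Each pair is joined by a walk, made of its two prefixes and the walk of its request. Let $a_0=\log^*n$ and $a_{i+1}=\exp^{(4)}(a_i)$. We maintain that at the start of iteration $i$ the walks of all pairs, active or not, have length and congestion at most $a_i$.

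\begin{quote}
\small\sl
\texttt{Advance}, iteration $i$:
\begin{itemize}
\item[1.] Deactivate all pairs with $x_l=v_l$.
\item[2.] Take a path from $x_l$ to $v_l$ inside the walk of each active pair. Apply Corollary~\ref{cor:serve} to these paths with $c=a_i$, and deactivate the served pairs.
\item[3.] For each residual pair, consider the end $z$ to which it is assigned. If the prefix ending at $z$ is not yet its entire fan path, extend it by one edge. Otherwise declare the request exceptional, charge it to $z$ unless it is already charged, and deactivate all of its pairs.
\end{itemize}
\end{quote}

In iteration $i$, an edge is added to at most $2\exp^{(3)}(a_i)$ prefixes, which preserves the invariant. A vertex is charged at most $\exp^{(3)}(a_i)$ times. If fan paths have length at most $\ell$, then no pair is active after $j=2\ell+1$ iterations. This number is bounded, so all the $a_i$ involved are tame and the corollary applies. For (ii), we run the protocols of the $j$ iterations one after another.
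\end{proof}

\subsection{Decomposing Along Small Cuts}

Let $\Gamma$ be an induced subgraph of $G$, with a set $U$ of \emph{roots}. We say that $(\Gamma,U)$ has \emph{radius} $r$ if every vertex is within distance $r$ of $U$ in $\Gamma$. Given $K$, the \emph{core} $Z$ is the set of vertices that have a $K$-fan in $\Gamma$ with all tips in $U$. In particular $U\subseteq Z$. For a vertex set $S$, let $\partial S$ be the set of edges of $\Gamma$ that leave $S$, and let $U_S$ be the set of their ends in $S$.

\begin{lemma}\label{lem:pieces}
Suppose that $(\Gamma,U)$ has radius $r$.
\begin{itemize}
\item[(i)] Every core vertex has a $K$-fan with tips in $U$ and total length at most $(2r+2)^K$.
\item[(ii)] The other vertices can be partitioned into connected \emph{pieces} $S$ with $|\partial S|<K$.
\item[(iii)] For each piece, $(\Gamma[S],U_S)$ has radius $r-1$, and $\Gamma[S]$ has diameter less than $2Kr$.
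\end{itemize}
\end{lemma}

\begin{proof}
For (i), contract $U$ and fix a spanning tree of depth at most $r$. Build a unit-capacity flow from the given vertex to $U$ by shortest augmenting paths. Suppose that the current flow uses $m$ edges. Removing them cuts the tree into at most $m+1$ subtrees of diameter at most $2r$, whose edges are available in both directions. A shortest augmenting path has at most $2r+1$ vertices in each subtree. So each augmentation multiplies $m+1$ by at most $2r+2$.

Part (ii) is an uncrossing argument as in~\cite{GH}. By Menger's theorem, the vertices outside $Z$ are exactly those covered by the sets $S$ with $S\cap U=\emptyset$ and $|\partial S|<K$. Choose a cover by such sets with minimum total size. We have
\[
|\partial(S\setminus S')|+|\partial(S'\setminus S)|\le|\partial S|+|\partial S'|.
\]
If two sets of the cover met, one of them could therefore be replaced by a smaller set. So the sets are disjoint, and we take their connected components.

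For (iii), a shortest path from a vertex of $S$ to $U$ takes at most $r-1$ steps before it leaves $S$. Thus $\Gamma[S]$ is covered by fewer than $K$ balls of radius $r-1$. A shortest path in $\Gamma[S]$ has at most $2r-1$ vertices in each ball.
\end{proof}

For each piece $S$, fix a shortest path from $S$ to $Z$, and let $\host(S)$ be its last vertex. For $y\in S$ put $\host(y)=\host(S)$. The \emph{access path} of $y\in U_S$ follows a shortest path inside $S$ to the start of the fixed path, and then follows that path to the host. A core vertex is its own host and has an empty access path.

\subsection{A Circuit for $k$ Rounds}

A \emph{circuit} is an acyclic system of gates and wires. Each gate is placed at a vertex. It computes a Boolean function of its incoming wires, which may depend on the protocol and on the input of that vertex. A wire is \emph{local} if both of its gates are at the same vertex. Every other wire follows a specified walk in $G$, and ends in a gate that just copies it for local use. Strings are sent with one wire per bit. A \emph{chain} is a directed path of wires, and the \emph{depth} is the largest length of a chain.

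Fix a $k$-round protocol. An \emph{environment} $\eta$ for $\Gamma$ specifies the bits that enter $\Gamma$ from the rest of $G$ in each round. It determines an execution on $\Gamma$. The following procedure builds a circuit that computes, at each vertex of $\Gamma$, its transcript in this execution. The number $K$ stays the same throughout the recursion.

\begin{quote}
\small\sl
\texttt{Build($\Gamma,U,r,\eta$):}\\
Find the core, the pieces and the hosts.
\begin{itemize}
\item[1.] {\it (Upload)} For each piece $S$, and each choice $\alpha$ of the bits entering $S$ over $\partial S$ in all $k$ rounds, call \texttt{Build($\Gamma[S],U_S,r-1,(\eta,\alpha)$)}. Each $y\in U_S$ uses its transcript in this call to compute the bits that it sends over $\partial S$. It passes them to its host along its access path.
\item[2.] {\it (Exchange)} For $t=1,\dots,k$ and each directed edge $(x,y)$ of $\Gamma$ with $\host(x)\ne\host(y)$, the host of $x$ computes the bit sent on $(x,y)$ in round $t$. It uses its uploads and its exchange bits of earlier rounds. It passes the bit to the host of $y$, along the two access paths and the edge.
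\item[3.] {\it (Download)} From its uploads and exchange bits, each core vertex computes its own transcript and the true value $\alpha_S$ of $\alpha$ for each piece $S$ that it hosts. It passes $\alpha_S$ along an access path to a vertex of $U_S$. From there $\alpha_S$ is copied, edge by edge, down a breadth-first tree of $\Gamma[S]$. Each $y\in S$ selects its transcript from the call with $\alpha=\alpha_S$.
\end{itemize}
\end{quote}

The wiring does not depend on the protocol or on the inputs. We name the nonlocal wires after the step that creates them. Both ends of an exchange wire are core vertices of its call, and we give them the fans from Lemma~\ref{lem:pieces}(i).

\begin{lemma}\label{lem:build}
Let $K=2k(r+1)$, where $r$ is the radius in the outermost call. The circuit has the following properties.
\begin{itemize}
\item[(a)] It computes all transcripts correctly.
\item[(b)] Its depth, the lengths of its walks and fans, and the congestion of its walks are at most $2^{K^{O(1)}}$.
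\item[(c)] A chain moves outward through a sequence of nested calls and contains at most $K/2$ exchange wires. After a download wire, it contains only download wires of the same piece and local wires.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of {\rm (a)}]
We use induction on $r$. For $r=0$ there are no pieces, and in general the uploads are correct by induction. Suppose that a core vertex knows all bits that enter it or its pieces before round $t$. The bits leaving a piece in round $t$ depend only on earlier rounds of $\alpha$. So the host can pad the known part of $\alpha_S$ with zeros and read these bits from the uploads. It also knows its own bits of round $t$. Together with the exchange bits of round $t$, this gives all bits that enter it or its pieces in round $t$. By induction on $t$, steps 2 and 3 are correct.
\end{proof}

\begin{proof}[Proof of {\rm (b)}]
Access paths have length at most $(2K+1)r$, and each of the at most $r+1$ levels of recursion adds $O(k+Kr)$ to the depth. The fans are short by Lemma~\ref{lem:pieces}(i).

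A vertex takes part in at most $(r+1)2^{kKr}$ calls. Within one call, every edge of an access path has an end in a piece. Each piece is adjacent to fewer than $K$ others, so it meets the access paths of at most $K^r$ pieces. A piece gives rise to at most $kK2^{kK}$ upload wires and $2kK$ exchange wires. Its download wires use each edge at most $2kK$ times. An edge between two core vertices carries $2k$ wires. Multiplying these bounds gives the congestion.
\end{proof}

\begin{proof}[Proof of {\rm (c)}]
Every wire stays within a call or goes from a call to its parent. The exchange wires of one call occur on a chain in increasing order of rounds. So a chain has at most $k(r+1)=K/2$ exchange wires.

A download leads only further down its tree, or to a selection gate at some $y\notin Z$. Such a $y$ is not a root of its call. So it uploads nothing in the parent call, where it is again outside the core. Its transcript therefore feeds only further selection gates at $y$.
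\end{proof}

We next choose the roots. Let $B(y,\rho)$ denote a ball in $G$. Put $\rho_0=0$, and for $0\le i<k$ let
\[
r_i=2\rho_i+k,\qquad K_i=2k(r_i+1),\qquad \rho_{i+1}=\rho_i+2D_i.
\]
Here $D_i=2^{K_i^{O(1)}}$ is chosen by Lemma~\ref{lem:build}(b) so that, in any circuit built with radius $r_i$, the tips of all exchange wires on a chain are within distance $D_i$ of its last gate. All of these numbers are bounded. Let
\[
Y_i=\big\{y:\ |B(y,\rho_{i+1})|\le n^{1/k}|B(y,\rho_i)|\big\}.
\]
Every vertex is in some $Y_i$, since otherwise $|B(y,\rho_k)|>n$. Let $U_i$ be a maximal subset of $Y_i$ whose balls of radius $\rho_i$ are disjoint. For every vertex $y$,
\begin{equation}\label{eq:roots}
|U_i\cap B(y,D_i)|\le n^{1/k}.
\end{equation}
Indeed, each $u$ in this set has $B(u,\rho_i)\subseteq B(y,D_i+\rho_i)\subseteq B(u,\rho_{i+1})$. So each of the disjoint balls $B(u,\rho_i)$ fills at least an $n^{-1/k}$ fraction of the middle ball.

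Let $\Gamma_i$ be induced by the vertices within distance $r_i$ of $U_i$. Our circuit is the union of the circuits \texttt{Build($\Gamma_i,U_i,r_i,0$)} over all $i$ with $Y_i\ne\emptyset$, where $K=K_i$ and the environment is all zeros. A vertex $y\in Y_i$ is within distance $2\rho_i$ of $U_i$, so $B(y,k)$ lies in $\Gamma_i$. Hence the $i$-th circuit computes the true transcript of $y$ in $G$.

Apply Lemma~\ref{lem:fans} to all exchange wires at once. Call an exchange wire \emph{robust} if its request is not exceptional. Call every other nonlocal wire \emph{fragile}. There may be $n^{\Omega(k)}$ chains, but they contain few different sets of fragile wires.

\begin{lemma}\label{lem:count}
At most $n^4$ sets occur as the set of fragile wires of a chain.
\end{lemma}

\begin{proof}
Fix the index $i$, the vertex $x$ of the first gate, and the vertex $y$ of the last gate. By Lemma~\ref{lem:build}(c), every call that the chain visits contains $x$. Its upload wires thus come from the at most $r_i$ nested pieces that contain $x$, which leaves a bounded number of candidates. Its download wires lie on the route to $y$ in a piece that contains $y$, which again leaves a bounded number.

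An exceptional wire of an inner call is charged to a vertex of $U_S$, for one of the pieces $S$ that contain $x$. Since $|U_S|<K_i$, there is a tame number of such wires. Finally, the chain has at most $k$ exceptional wires from the outermost call, and each is charged to a vertex of $U_i\cap B(y,D_i)$. By~\eqref{eq:roots}, for some tame $a$ the total number of sets is at most
\[
kn^2\cdot2^a\cdot\big(an^{1/k}\big)^k\le n^4.\qedhere
\]
\end{proof}

\subsection{Evaluating the Circuit in $O(\log n)$ Rounds}

Let $h\ge1$ be a bounded upper bound on the depth. Put $N=6h$ and $T=\lceil7\log n/(\gamma h)\rceil$. We write bits as $\pm1$ and set $\sgn(0)=1$. The receiving end of each wire keeps an integer counter, initially $0$. A gate with function $f$ and incoming counters $z_1,\dots,z_m$ has the \emph{value}
\[
f(\sgn z_1,\dots,\sgn z_m)\cdot\min\{N,|z_1|,\dots,|z_m|\}.
\]

\begin{quote}
\small\sl
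\texttt{Evaluate:}\\
Perform $N$ stages. In each stage, every wire is sent the value that its source gate had at the start of the stage. This takes three phases of $T$ rounds, followed by an update.
\begin{itemize}
\item[1.] A fragile wire sends the value along a path inside its walk. A robust wire from $x$ to $v$ sends a copy to each $x_l$ along the corresponding prefix.
\item[2.] Each copy is sent from $x_l$ to $v_l$ by Lemma~\ref{lem:fans}(ii).
\item[3.] Each copy is sent from $v_l$ back along its prefix to $v$, which takes the most frequent value.
\item[4.] Every counter moves one unit toward the value received, or stays if it already equals that value. Local wires receive their values exactly.
\end{itemize}
At the end, each party outputs the signs of the gates that compute its transcript.
\end{quote}

\begin{proof}[Proof of Theorem~\ref{thm:block}]
The protocol takes $3NT\le(126/\gamma)\log n+18h=O(\log n)$ rounds, with a constant that does not depend on $k$.

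A value has $w=\lceil\log(2N+1)\rceil$ bits. Phase 2 applies Lemma~\ref{lem:fans}(ii) $w$ times, which fits in $T$ rounds because $h$, $w$ and $j$ are bounded. Phases 1 and 3 use Theorem~\ref{thm:relay}, with $w$ single-interval tracks for each path. The theorem applies because lengths and congestion are tame. The value on a path is then correct outside an event of probability at most $p=w2^{-\gamma T}$, determined by the noise on that path during that phase. Note that $p^h\le w^hn^{-7}$.

We say that a fragile wire \emph{fails} in a stage if its event occurs. A copy fails if the event of one of its two prefixes occurs. A robust wire with $K$ copies fails if at least $K/2$ of them do. We exclude three noise events.

The first is the error event of Lemma~\ref{lem:fans}(ii), in any of its applications. The second is that some robust wire has at least $h$ failures of copies, counted over all stages. The paths of a fan are edge-disjoint, so for a given wire these $KN$ possible failures are independent. There are at most $n^3$ robust wires, so this event has probability at most $n^3\,2^{K_{k-1}N}(2p)^h$. The third is that, for some set counted in Lemma~\ref{lem:count}, there are at least $h$ stages in which a wire of the set fails. Stages are independent, so this has probability at most $n^4\,2^N(hp)^h$. The sum of the three probabilities is a bounded multiple of $n^{-3}$, and hence at most $n^{-2}$.

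Outside these events, a wire that does not fail in a stage receives the value that was sent. A robust wire with $K$ copies fails in fewer than $2h/K$ stages. By Lemma~\ref{lem:build}(c), every chain then has fewer than $2h$ stages in which one of its wires fails.

Define the \emph{margin} of a counter or a gate to be its current value times its correct bit. The margin of a gate is at least the minimum of $N$ and the margins of its counters. This is clear if all of those margins are positive. Otherwise the smallest one equals $-|z_i|$ for some $i$, and the gate has absolute value at most $|z_i|$.

We claim that after $s$ stages, every wire has margin at least
\begin{equation}\label{eq:margin}
s-\ell-2F
\end{equation}
for some chain that ends with this wire. Here $\ell$ is the length of the chain, and $F$ is the number of stages so far in which one of its wires failed.

The claim holds for $s=0$. If the wire fails in stage $s$, its margin drops by at most one. We keep the same chain, for which $F$ grows by one. If the wire does not fail, its new margin is at least the smaller of its old margin plus one and the old margin of its source gate. In the first case we again keep the chain. In the second case the new margin is at least $N\ge s$, or at least the old margin of a wire entering that gate. We then extend the chain of that wire. This proves the claim.

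For $s=N$, the bound~\eqref{eq:margin} is at least $6h-h-4h>0$. So every counter has the correct sign, and all outputs are correct.
\end{proof}

\subsection{Protocols of Arbitrary Length}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k=\lfloor c_0\log^*\log^*n\rfloor$ and $j=\lfloor k/\lceil\log|\Sigma_0|\rceil\rfloor$. Let $T$ be a multiple of $j$ with $2R+40j\le T\le2R+41j$. Take the $T$-round protocol given by the Rewinding Lemma, and cut it into segments of $j$ rounds. Each segment is a binary protocol of at most $k$ rounds, whose inputs are the current histories of the parties. We simulate the segments in order by Theorem~\ref{thm:block}. This takes at most $(2R/j+41)C_0\log n$ rounds.

The error events of the segments depend only on the noise, so they are independent. Let $W$ be the set of rounds in segments whose error event occurs. Only symbols of these rounds can be corrupted, so we may take $X$ to be the set of all pairs $(e,t)$ with $t\in W$.

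Any $m$ rounds meet at least $m/j$ segments, so $W$ is $n^{-2/j}$-sparse. By the Shadow Lemma, applied to a single edge, $W^*$ is $n^{-1/(5j)}$-sparse. By the Rewinding Lemma, the simulation is correct unless $W^*$ contains at least $T/4$ of the $T$ rounds. The probability of this is at most
\[
2^Tn^{-T/(20j)}\le n^{-T/(40j)}\le n^{-1-R/(20j)}.\qedhere
\]
\end{proof}

\section{Discussion}

We have shown that no undirected topology forces logarithmic overhead under random bit flips. Two questions remain.

First, what is the exact worst case? Our saving is small for two reasons. The radii $\rho_i$ grow like a tower in $k$, and each iteration of \texttt{Advance} then increases the congestion by a constant number of exponentials. The second loss reflects a real feature of the method. A graph of degree $d$ may have no cycle shorter than about $\log n/\log d$. So links of congestion $c$ can be sent around cycles in $o(\log n)$ rounds only if $d$ is exponentially large in $c$. This is not a lower bound for general schemes, and we do not know whether any graph is asymptotically harder than the star.

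Second, our scheme is tailored to the graph, while that of~\cite{RS94} needs essentially no knowledge of it. Can sublogarithmic overhead be achieved when the parties initially know only their neighbors, without a long preprocessing phase and with efficient local computation?

\appendix

\section{Proofs of Lemmas~\ref{lem:shadow} and~\ref{lem:rewind}}\label{app:tree}

\begin{proof}[Proof of Lemma~\ref{lem:shadow}]
Let $|Y|=j\ge1$, and suppose that $Y\subseteq X^*$. A minimal cover of $Y$ by dense sets splits into two families of pairwise disjoint sets, by taking alternate intervals on each edge. One of the two families has total size $m\ge j/2$, and each of its members meets $Y$.

Such a family is specified by the first point of $Y$ in each member, the sizes of the members, and the position of each first point within its member. This gives at most $2^j\cdot2^m\cdot2^m$ families of total size $m$. For a fixed family, a quarter of its points lie in $X$ with probability at most $2^mq^{m/4}$. So for small $q$,
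\[
\Pr[Y\subseteq X^*]\le2^j\sum_{m\ge j/2}\big(8q^{1/4}\big)^m\le\big(12q^{1/8}\big)^j\le q^{j/10}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rewind}]
Extend the protocol with zeros after round $R$. Each party keeps a stack. Entry $i$ records the bits received in round $i-1$ and the bits sent in round $i$. In each round the party pushes or pops one entry. It reports to each neighbor, through a tree code, either the pop or the bit pushed for that neighbor.

A party with a stack of height $p$ first decodes the stacks of its neighbors, ignoring any pop of an empty stack. It checks that all of them have height at least $p$, and that its own entries are the ones that the protocol prescribes given these stacks. If so, it pushes the next prescribed entry. Otherwise it pops. At the end it reads its transcript from the first $R+1$ entries.

After $t$ rounds, let $p_v$ be the height of the stack of $v$, so that $p_v\equiv t\pmod2$. Let $a_v\le p_v$ be the length of its longest prefix that agrees with the noiseless execution. Put
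\[
Q_v=\frac{t+p_v}{2}-a_v\ \ge\ \frac{t-a_v}{2}.
\]
Initially $Q_v=0$. In a round, $Q_v$ grows by one if $v$ pops while $a_v=p_v$, or pushes without increasing $a_v$. Otherwise it is unchanged. We show that if $v$ decodes correctly and $Q_v$ grows, then some neighbor $u$ had $Q_u\ge Q_v+1$ before the round.

Suppose that $v$ pops while $a_v=p_v$. If every neighbor had $a_u\ge p_v-1$, then $p_u\ge p_v$ by parity, and the check would pass. So some neighbor has $a_u\le p_v-2$, and $Q_u\ge(t-a_u)/2\ge Q_v+1$.

Suppose that $v$ pushes without increasing $a_v$. Then entry $a_v+1$ is wrong, although it is prescribed by the first $a_v$ entries of the neighbors. So some neighbor has $a_u\le a_v-1$. The check gives $p_u\ge p_v$, and again $Q_u\ge Q_v+1$.

If $v$ outputs a wrong transcript, then $a_v\le R$ at time $T$, and so $Q_v\ge T/4$. Put $v_T=v$ and go backward in time. If $v_t$ decoded wrongly after round $t-1$, put $v_{t-1}=v_t$. By~\eqref{eq:tree}, some edge $e$ entering this vertex has $(e,t-1)\in X^*$. Otherwise let $v_{t-1}$ maximize $Q$ at time $t-1$ among $v_t$ and its neighbors. Along this sequence $Q$ drops only in the first case, and then by at most one. So the first case occurs at least $T/4$ times.
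\end{proof}

\section{Proof of Lemma~\ref{lem:cycle}}\label{app:cycle}

\begin{proof}
To \emph{split} a graph at degree $d$ is to replace each vertex of degree $x$ by $\lceil x/d\rceil$ vertices of degree at most $d$, which share its edges. If the graph has $m$ edges and average degree at least $d$, the result has at most $4m/d$ vertices. Splitting preserves our assumptions on blocks and on small subgraphs. The edges of a cycle in the split graph contain a cycle of the original graph. So we may split freely.

Let $d=b^{13}$. Take the given subgraph, with $m\le b^t$ edges, and split it at degree $d$ to obtain $F$. For a block $C$, let $V(C)$ be the set of ends of its edges in the graph under discussion. Then $|V(C)|\le2t$ and $\sum_C|V(C)|\le2bm$. Let $\rho$ be the smallest even integer with $b^\rho\ge t^{18}$. We have $b^\rho\le t^{20}$ and $\rho\le t/2$.

\medskip\noindent\emph{Removing nearby conflicts.}
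Let $Y$ be a set of at most $2t$ vertices. The walks of length at most $2\rho$ from $Y$ stay in a subgraph with at most $4td^{2\rho}\le t^{600}$ edges. This subgraph can be oriented with out-degree at most $b$. Its adjacency matrix is then $M+M^{\mathsf T}$, where $M$ has row sums at most $b$ and column sums at most $d$. So its norm is at most $2\sqrt{bd}=2b^7$. For $i\le2\rho$, there are therefore at most $|Y|(2b^7)^i$ walks of length $i$ with both ends in $Y$.

An \emph{obstacle} is a cycle of length at most $2\rho$, or a path with between $2$ and $2\rho$ edges whose first and last edges lie in a common block. Keep each edge of $F$ independently with probability $p=b^{-8}$. Apply the bound above to single vertices and to the sets $V(C)$, and recall that a block has at most two edges at a vertex. The expected number of surviving obstacles is at most
\[
\frac{4m}{d}\sum_{i\ge2}(2b^7p)^i+4\cdot2bm\cdot p^2\sum_{i\ge0}(2b^7p)^i\le\frac{4m}{b^{13}}+\frac{16m}{b^{15}}\le\frac{pm}{2}.
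\]
Delete one edge from each surviving obstacle. For some outcome, at least $pm/2$ edges remain, so the average degree is at least $pd/4\ge b^4$. Split this graph at degree $b^4$ to obtain $F'$. It has no obstacles, maximum degree at most $b^4$, average degree at least $b^4/2$, and $N\le b^t$ vertices.

\medskip\noindent\emph{Avoiding distant conflicts.}
Let $A$ be the adjacency matrix of $F'$. The number of closed walks $x_0,\dots,x_t=x_0$ is $\tr A^t\ge(b^4/2)^t$. Choose one of them uniformly at random.

The universal cover of each component is a tree whose adjacency operator has norm at most $2b^2$. A closed walk whose edges contain no cycle lifts to a closed walk in this tree. So there are at most $N(2b^2)^t$ such walks, and their total probability is at most $(4/b)^t<1/2$. Similarly, since the girth exceeds $2\rho$, all walks of length $\rho$ between two given vertices lift to walks with the same ends. So every entry of $A^\rho$ is at most $(2b^2)^\rho$.

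Let $P_C$ be the coordinate projection onto $V(C)$. Counting the closed walks with $x_0,x_i\in V(C)$, and summing over $C$, gives
\[
f(i)=\sum_C\tr\big(P_CA^iP_CA^{t-i}\big).
\]
Let $u_\mu$ be an orthonormal eigenbasis of $A$, with eigenvalues $\lambda_\mu$. For even $i$ with $0<i<t$,
\[
f(i)=\sum_{\mu,\nu}W_{\mu\nu}|\lambda_\mu|^i|\lambda_\nu|^{t-i},\qquad W_{\mu\nu}=W_{\nu\mu}=\sum_C\langle u_\mu,P_Cu_\nu\rangle^2.
\]
This expression is convex in $i$ and symmetric about $t/2$. Hence $f(i)\le f(\rho)$ for all even $i$ with $\rho\le i\le t-\rho$.

A vertex lies in at most $b^5$ sets $V(C)$. So the symmetric matrix $\sum_CP_CA^\rho P_C$ has row sums, and thus norm, at most $2tb^5(2b^2)^\rho$. The matrix $A^{t-\rho}$ is positive semidefinite, and by H\"older's inequality
\[
\tr A^{t-\rho}\le N^{\rho/t}(\tr A^t)^{1-\rho/t}\le(2/b^3)^\rho\,\tr A^t.
\]
It follows that
\[
\frac{f(\rho)}{\tr A^t}\le2tb^5(4/b)^\rho\le2t^6b^{-\rho/2}\le2t^{-3}.
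\]
The distribution of the walk is invariant under rotation. So with probability at least $1-2/t$, no set $V(C)$ contains the vertices at two even positions whose cyclic distance is at least $\rho$.

Fix a walk that has this property and whose edges contain a cycle. Suppose that two distinct edges of the walk lie in a common block. Each has an end at an even position, and these positions must be at cyclic distance less than $\rho$. The two edges, together with a shortest path between them, would then contain an obstacle. So the walk meets each block in at most one edge, and any cycle among its edges is as required.
\end{proof}

\end{document}
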